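\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Roman{Thm}}
\newtheorem{keythm}{Theorem}
\renewcommand{\thekeythm}{\Alph{keythm}}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\newtheorem{rema}[lemm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\Bp}{B_{\rm per}}

\begin{document}
\title[Sublevel sets of the core entropy]{The Sublevel Sets of the Core Entropy Are Connected in Every Degree}
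\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a polynomial $f$ of degree $d\ge2$, let $h(f)$ be the growth rate of the number of periodic external rays that land together with another ray. This is a continuous extension of Thurston's core entropy, and it equals $\log d$ times the biaccessibility dimension. We prove that for all $d\ge2$ and $t\ge0$ the monic centered polynomials with connected Julia set and $h(f)\le t$ form a continuum. The same holds in every family with prescribed multiplicities of the critical points. As a consequence, each polynomial in the connectedness locus is joined to $z^d$ by a continuum on which $h$ is monotone. In degree two the connectedness is a theorem of Luo, Tan, Yang and Yao.
\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction and Main Results}

Throughout this paper $f$ is a monic centered polynomial of degree $d\ge2$. Such polynomials form a space $\Pc_d\cong\bbC^{d-1}$, and those with a connected Julia set form the connectedness locus $\Cc_d$. The locus $\Cc_2$ is the Mandelbrot set $\M$. Our purpose is to prove that the sublevel sets of the core entropy in $\Cc_d$ are connected, whatever the degree.

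We begin with what is known. Milnor conjectured that, among real polynomials of a given degree and shape with real critical points, the maps of a given entropy form a connected set. This holds in degree two by \cite{MT88}, in degree three by \cite{MTr00}, and in all degrees by \cite{BvS15}. For a complex polynomial that is post-critically finite (PCF), Thurston replaced the real interval by the Hubbard tree \cite{TBY20}. We call the entropy on this tree the {\bf classical core entropy}. For quadratics it is monotone along the veins of $\M$ \cite{Li07,Tiozzo15} and it extends continuously to $\M$ \cite{DS20,Tiozzo16}. Luo, Tan, Yang and Yao obtained the extension as the lower envelope $h_{\rm core}$ of their generalized core entropy, and proved the following.

\begin{theorem*}[\cite{LTYY}]
The function $h_{\rm core}$ is continuous on $\M$, and the set $\{c\in\M: h_{\rm core}(c)\le t\}$ is a continuum for each $t\ge0$.
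\end{theorem*}

The first half of this statement now has a counterpart in every degree. Gao and Tiozzo \cite{GT22} proved continuity on the space of critical portraits and on the set of PCF polynomials. Let $B(f)$ be the set of angles of the smooth external rays that land together with another smooth ray. Gao \cite{Gao26} has recently proved that $\log d\cdot\dim_HB(f)$, which is the classical core entropy when $f$ is PCF, is continuous on all of $\Pc_d$.

The proof of the second half uses pairs of parameter rays that cut $\M$ in two. For $d\ge3$ the locus $\Cc_d$ is neither planar nor locally connected, and no comparable system of veins is available. The closest result in higher degree that we know of is due to Y.~Luo and Park \cite{LP22}. It says that a PCF polynomial has core entropy zero exactly when it lies in the main molecule of $\Cc_d$. We shall treat all polynomials and all values of the entropy.

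It is convenient to measure entropy by periodic rays. Let $\sigma(x)=dx$ on $\bbT=\bbR/\bbZ$. An external ray is {\bf smooth} if it does not run into an iterated preimage of a critical point.

\begin{defi}\label{def:h}
A periodic angle is {\bf stable} for $f$ if its ray is smooth and lands at a repelling point. Let $\Bp(f)$ be the set of stable angles whose ray lands together with the ray of another stable angle. The {\bf core entropy} of $f$ is
\[
h(f)=\limsup_{n\to\infty}\frac1n\log^+\#\{x\in\Bp(f):\sigma^n(x)=x\}.
\]
\end{defi}

Our first result identifies $h$ with the functions above.

\begin{Thm}\label{theo:h}
The function $h$ is continuous on $\Pc_d$, and $h(f)=\log d\cdot\dim_HB(f)$. It equals the classical core entropy on PCF polynomials, and it equals $h_{\rm core}$ on $\M$.
\end{Thm}

This is a variant of Gao's theorem. We deduce the continuity of $h$ from \cite{GT22}. The preprint \cite{Gao26} is used only to identify $h$ with the other functions, and the next two theorems do not depend on it.

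Let $G_f$ be the Green function of $f$, and let $M(f)$ be its largest value at a critical point. The function $M$ is continuous and proper \cite{BH88}, and $\Cc_d=M^{-1}(0)$. Given positive integers $\mm=(m_1,\dots,m_\nu)$ with sum $d-1$, put
\[
\Pc(\mm)=\Big\{f\in\Pc_d: f'(z)=d\prod_{i=1}^\nu(z-c_i)^{m_i}\ \text{for some}\ c_1,\dots,c_\nu\in\bbC\Big\}.
\]
The $c_i$ need not be distinct. Thus $\Pc(1,\dots,1)=\Pc_d$, while $\Pc(d-1)$ is the family $z^d+c$. The principal result is the following.

\begin{Thm}\label{theo:main}
For all $d\ge2$ and $t\ge0$ the set $\{f\in\Cc_d:h(f)\le t\}$ is a continuum. More generally, for all $\mm$ and all $t,r\ge0$ the set
\[
\{f\in\Pc(\mm): h(f)\le t,\ M(f)\le r\}
\]
is a continuum.
\end{Thm}

It yields a substitute in every degree for monotonicity along veins.

\begin{Thm}\label{theo:vein}
For every $f\in\Cc_d\cap\Pc(\mm)$ there is a continuum $W\subset\Cc_d\cap\Pc(\mm)$, containing $f$ and $z^d$, which $h$ maps onto $[0,h(f)]$ with connected fibers.
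\end{Thm}

\begin{rema}
Sublevel sets cannot be replaced by level sets. For $0<t\le h(z^2+i)$, the set $\M\cap h^{-1}(t)$ meets both the $1/2$-limb and the $1/3$-limb and misses the closed main cardioid, so it is disconnected. Two questions are left open here. For $d\ge3$ we do not prove that $h$ is the lower envelope of the generalized core entropy of \cite{LTYY}. Nor do we decide whether the continua of Theorem \ref{theo:main} are cellular, as $\Cc_d$ is.
\end{rema}

The proof of Theorem \ref{theo:main} needs no rigidity or local connectivity of parameter space. We first join $f$, at constant entropy, to a polynomial whose critical points all escape at the same rate. Such a polynomial is described by a critical portrait. We then prune a Hubbard tree, one angle at a time, and obtain a piecewise linear path of portraits that ends at a unicritical one. The entropy does not increase from one corner of the path to the next, but it may be large in between. Each interval of large entropy is bypassed by going down a parameter ray to a Misiurewicz polynomial and coming back along another ray. The pruning is modeled on the stunted sawtooth maps of \cite{MTr00,BvS15}. The device of pulling back an arc until it captures a critical value comes from the theory of orbit portraits \cite{GM93,Milnor00}.

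Section \ref{sec:general} relates polynomials to portraits and proves Theorem \ref{theo:h}. Section \ref{sec:pruning} develops the pruning and proves Theorems \ref{theo:main} and \ref{theo:vein}. The three main intermediate steps are Theorems \ref{theo:portrait} to \ref{theo:descent}.

\section{General Theory of Periodic Rays and Critical Portraits}\label{sec:general}

Subsection \ref{sub:known} collects known facts. Subsection \ref{sub:portrait} shows that $h$ is continuous on the space of portraits. Subsection \ref{sub:escape} joins an arbitrary polynomial to a portrait, and Subsection \ref{sub:h} proves Theorem \ref{theo:h}.

\subsection{Stable Rays and Critical Portraits}\label{sub:known}
The next lemma is classical; see \cite{DH84} and \cite[Appendices A and B]{GM93}.

\begin{lemm}\label{lem:stable}
Let $f\in\Pc_d$.
\begin{enumerate}[(1)]
\item All but finitely many periodic angles are stable for $f$.
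\item Smooth periodic rays that land together have the same period.
\item If $x$ and $y$ are stable for $f$, they are stable for all $g$ near $f$, and their rays land together for $g$ if and only if they do for $f$.
\end{enumerate}
\end{lemm}

For (1), recall that a smooth periodic ray lands at a repelling point or at one of the finitely many parabolic points. A periodic ray that is not smooth has in its orbit one of the finitely many rays that end at a critical point.

\begin{defi}
Write $f\asymp g$ if any two angles that are stable for both $f$ and $g$ have rays that land together either for both maps or for neither.
\end{defi}

By Lemma \ref{lem:stable}(3) the relation $\asymp$ is closed in $\Pc_d\times\Pc_d$. If $f\asymp g$, then $\Bp(f)$ and $\Bp(g)$ differ by a finite set, by (1) and (2). Hence $h(f)=h(g)$.

Regard $\bbT$ as the boundary of the unit disk. A {\bf critical chord} joins two distinct angles with the same image under $\sigma$, and this image is its {\bf critical value}. A {\bf portrait} $\Theta$ is a $(d-1)$-tuple of non-crossing critical chords that cut the disk into $d$ regions, each meeting $\bbT$ in a set of length $1/d$. These $d$ open subsets of $\bbT$, from which the ends of the chords are excluded, are the {\bf pieces}. On each piece $\sigma$ is injective and preserves cyclic order. The portraits form a compact space under convergence of the chords. Chords of $\Theta$ may share an end. The convex hulls of the components of their union are the {\bf polygons} of $\Theta$, and they form a primitive major in the sense of \cite{TBY20,GT22}.

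An angle whose orbit avoids the ends of the chords has an {\bf itinerary}, namely the sequence of pieces that it visits. A {\bf leaf} of $\Theta$ is a chord joining two distinct angles with the same itinerary.

\begin{prop}[\cite{Goldberg94,Kiwi05,DF08}]\label{prop:shift}
For each portrait $\Theta$ and each $r>0$ there is a unique $f_{\Theta,r}\in\Pc_d$ such that all critical points have potential $r$ and the two rays of each chord end at a common critical point. Moreover:
\begin{enumerate}[(1)]
\item $f_{\Theta,r}$ is continuous in $(\Theta,r)$, and every polynomial whose critical points all have potential $r$ has this form.
\item The critical points correspond to the polygons. The multiplicity of a critical point is the number of chords of $\Theta$ in its polygon.
\item A ray is smooth exactly when its angle has an itinerary. Smooth rays land, and two of them land together exactly when the itineraries agree.
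\end{enumerate}
\end{prop}

So $\Bp(\Theta):=\Bp(f_{\Theta,r})$ is the set of ends of periodic leaves, and $h(\Theta):=h(f_{\Theta,r})$ does not depend on $r$. Leaves with different itineraries are disjoint. If a rational angle $x$ has the same itinerary as $\sigma^j(x)$ for some $j\ge1$, then $x$ is periodic, because $\sigma^j$ is injective on the angles with that itinerary. Therefore
\begin{equation}\label{eq:disjoint}
\text{a strictly preperiodic leaf is disjoint from all its forward images.}
\end{equation}
A {\bf class} of $\Theta$ is a maximal set of at least two periodic angles with a common itinerary. Classes are finite and pairwise unlinked. A {\bf cycle} of $\Theta$ is the union of the forward images of a class. The cycles partition $\Bp(\Theta)$.

A portrait is {\bf strictly preperiodic} if all ends of its chords are. A polynomial is {\bf Misiurewicz} if all its critical points are strictly preperiodic.

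\begin{prop}[\cite{BFH92,Kiwi05}; {\cite[Theorem 4 and Corollary 17.2]{Kiwi97}}]\label{prop:landing}
Let $\Theta$ be strictly preperiodic. There is a unique Misiurewicz polynomial $f_\Theta\in\Pc_d$ for which the two rays of each chord land at a common critical point. Every critical point of $f_\Theta$ occurs in this way. Rational rays with the same itinerary land together, and $f_{\Theta,r}\to f_\Theta$ as $r\to0$.
\end{prop}

\subsection{The Entropy of a Portrait}\label{sub:portrait}
In this subsection we obtain the following.

\begin{keythm}\label{theo:portrait}
The function $\Theta\mapsto h(\Theta)$ is continuous. If $\Theta$ is strictly preperiodic, then $h(\Theta)$ is the classical core entropy of $f_\Theta$.
\end{keythm}

Gao and Tiozzo proved this for the growth rate of a certain graph, which we now recall. For a piece $L$, let $\kappa_L$ be the continuous monotone circle map of degree one that equals $\sigma$ on $L$ and is constant on each component of $\bbT\setminus L$. Let $Q_1,\dots,Q_s$ be the polygons. A {\bf symbol} is a pair $p=(k,i)$ with $1\le k\le s$ and $i\ge1$. Its height is $i$ and its angle is $x_p=\sigma^i(Q_k)$. We call the angles $x_p$ postcritical. Only finitely many of them are periodic.

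If a polygon $Q_l$ adjacent to $L$ has $x_p$ and $L$ in different components of $\bbT\setminus Q_l$, put $\kappa_L(p)=(l,1)$ and say that $p$ is {\bf reset}. Otherwise put $\kappa_L(p)=(k,i+1)$. In both cases the angle of $\kappa_L(p)$ is $\kappa_L(x_p)$.

The graph $\Gamma(\Theta)$ has the ordered pairs of symbols as vertices. It has an edge with label $L$ from $(p,q)$ to $(\kappa_L(p),\kappa_L(q))$ whenever $\kappa_L(x_p)\ne\kappa_L(x_q)$, that is, whenever $L$ meets both open arcs bounded by $x_p$ and $x_q$. Let $C_n$ be the number of closed paths of length $n$. All symbols on such a path have height at most $n$.

\begin{theorem*}[{\cite[Theorem 1.1 and its proof]{GT22}}, \cite{Gao20}]
The number $\limsup\frac1n\log^+C_n$ depends continuously on $\Theta$. For strictly preperiodic $\Theta$ it is the classical core entropy of $f_\Theta$.
\end{theorem*}

The graph in \cite{GT22} uses unordered pairs, and it also has edges into pairs with equal angles. Those edges lie on no closed path. Ordering the pairs does not alter the growth rate, since two loops at a vertex that reverse the order compose to one that preserves it.

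\begin{proof}[{\bf Proof of Theorem \ref{theo:portrait}}]
Let $b_n$ be the number of angles in $\Bp(\Theta)$ fixed by $\sigma^n$. It is enough to show that
\[
C_n\le (sn)^2\big(b_n+O(1)\big)\qquad\text{and}\qquad b_n\le sn\big(C_n+O(n)\big).
\]
For a word $\omega=L_0\cdots L_{n-1}$ put $\kappa_\omega=\kappa_{L_{n-1}}\circ\dots\circ\kappa_{L_0}$. This map equals $\sigma^n$ on the open set $Z_\omega$ of angles that follow $\omega$ for $n$ steps. It is constant on each component of $\bbT\setminus Z_\omega$, and there are at most $sn$ such constant values. So $Z_\omega$ has at most $sn$ components, and each contains at most one fixed point of $\kappa_\omega$.

Consider a closed path at $(p,q)$ with label $\omega$. Then $\kappa_\omega$ maps each of the two closed arcs bounded by $x_p\ne x_q$ onto itself and fixes its ends. Its slopes are $0$ and $d^n$. Of two consecutive fixed points, one has slope $d^n$ on the side facing the other. So each of the two arcs contains a fixed point of $\sigma^n$ that has a one-sided neighborhood in $Z_\omega$. A bounded number of words $\omega$ arise from periodic postcritical angles in this way. For any other $\omega$ the two fixed points are distinct and lie in $Z_\omega$, so they bound a periodic leaf with itinerary $\omega^\infty$. The path is determined by $(p,q)$ and $\omega$. This gives the first inequality.

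Conversely, let $zz'$ be a leaf whose ends are fixed by $\sigma^n$, with itinerary $\omega^\infty$. Each of the two open arcs bounded by it contains a postcritical angle. Otherwise that arc could be pulled back $n$ times along the orbit of the leaf, and would be $d^n$ times shorter than itself. Choose symbols $p_0,q_0$ with angles in different arcs. Their images stay on different sides of the images of $zz'$, so we get an infinite path $(p_j,q_j)$ with label $\omega^\infty$. The angles of $p_0,p_n,p_{2n},\dots$ form a monotone orbit of $\kappa_\omega$ in an invariant arc. This orbit is eventually constant, because the slopes are $0$ and $d^n$. The same holds for $q_0,q_n,\dots$.

The outcome of a reset depends only on the angle and the label. So if both symbols are reset infinitely often, the path is eventually $n$-periodic and we get a closed path with label $\omega$. Suppose instead that $p_j$, say, is not reset for large $j$. Then its angle is eventually a periodic postcritical angle. For large $j$, either the angle of $q_j$ is also of this kind, or $q_j$ has height at most $n$. Moreover, each label is then the piece of the first region crossed by the chord from $x_{p_j}$ to $x_{q_j}$. Thus $\omega$ is determined by one of $O(n)$ pairs of angles. Each word accounts for at most $sn$ angles, and the second inequality follows.
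\end{proof}

\subsection{From a Polynomial to a Portrait}\label{sub:escape}
We parametrize $\Pc(\mm)$ by $\bbC^\nu$, using as coordinates $f(0)$ and the points $c_i$, which satisfy $\sum m_ic_i=0$. The parametrization is proper, so $\Pc(\mm)$ is closed in $\Pc_d$. In this subsection we work in $\bbC^\nu$.

\begin{keythm}\label{theo:escape}
Let $f\in\Pc(\mm)$ and $r>M(f)$. There are a portrait $\Theta$ and a continuum $E\subset\Pc(\mm)\cap\{M\le r\}$ that contains $f$ and $f_{\Theta,r}$, such that $g\asymp f$ for all $g\in E$.
\end{keythm}

Let $\phi_g$ be the B\"ottcher map of $g$. Put $\Phi_i(g)=\phi_g(g^n(c_i))$, which is defined and holomorphic where $d^nG_g(c_i)>M(g)$. The integer $n$ will always be large. The function $\Phi_i$ is not constant on any open set. Otherwise $G_g(c_i)$, which is pluriharmonic where it is positive, would be constant on a component of $\{G_g(c_i)>0\}$, and then on all of $\bbC^\nu$ by continuity.

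Call $g$ {\bf irrational} if $\arg\Phi_i(g)\in\bbT$ is irrational for every escaping $c_i$. This does not depend on $n$. Irrational maps are dense, by Baire's theorem. A ray that is not smooth has a forward image with one of the angles $\arg\Phi_i(g)$. So all periodic rays of an irrational map are smooth.

\begin{lemm}\label{lem:radial}
Let $g_0$ be irrational, with $M(g_0)<r$ and all critical points escaping. There is a path in $\Pc(\mm)\cap\{M\le r\}$ from $g_0$ to some $f_{\Theta,r}$, along which all critical points escape and all $\arg\Phi_i$ are constant.
\end{lemm}

\begin{proof}
Choose $0<r'<\min_iG_{g_0}(c_i)$, $r''>r$, and $n$ with $d^nr'>r''$. The map $(\Phi_1,\dots,\Phi_\nu)$ is proper and holomorphic from $\{g: r'<G_g(c_i)<r''\ \text{for all}\ i\}$ to a product of $\nu$ annuli. It is therefore a finite branched covering, and paths can be lifted. Lift the path that increases each modulus to $\exp(d^nr)$ and keeps each argument fixed.
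\end{proof}

\begin{lemm}\label{lem:X}
Let $O\subset\{M<r\}$ be open and nonempty. Let $g_0\in O$ be irrational and have the largest number of escaping critical points that occurs in $O$, say $c_1,\dots,c_j$. If $j<\nu$, there is an irreducible analytic subset $X$ of $\{M<r\}$ through $g_0$ on which $\Phi_1,\dots,\Phi_j$ are constant, and such that $X\cap O$ is not dense in $X$.
\end{lemm}

\begin{proof}
Take $n$ with $d^nG_{g_0}(c_i)>r$ for $i\le j$. The equations $\Phi_i=\Phi_i(g_0)$, $i\le j$, define a closed analytic subset of $\{M<r\}$. Let $X$ be an irreducible component through $g_0$, so that $\dim X\ge\nu-j\ge1$. On $X\cap O$ the remaining critical points do not escape, and hence $M=M(g_0)$ there. If $X\cap O$ were dense in $X$, then $X$ would be a compact analytic set of positive dimension in $\bbC^\nu$. This is impossible.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{theo:escape}}]
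Fix $N$. Let $\Omega$ be the open set of those $g$ with $M(g)<r$ for which all angles of period at most $N$ are stable. Let $Z$ be the set of $g$ such that some $g^k$, $k\le N$, has a fixed point of multiplier $1$. It is a proper algebraic subset, because $z^d\notin Z$. Every irrational $g\notin Z$ with $M(g)<r$ lies in $\Omega$. So $\Omega$ is dense in $\{M<r\}$.

Let $O$ be a component of $\Omega$. Choose $g_0\in O\setminus Z$ as in Lemma \ref{lem:X}, and suppose $j<\nu$. The set $X\setminus Z$ is connected and dense in $X$. Its intersection with $O$ is relatively open. It is also relatively closed. Indeed, at a limit point in $X\setminus Z$ the points $c_i$ with $i>j$ do not escape, so the limit is irrational and lies in $\Omega$, hence in $O$. Thus $X\cap O$ is dense in $X$, contrary to Lemma \ref{lem:X}. Therefore $j=\nu$.

Along the path of Lemma \ref{lem:radial} all periodic points are repelling and all periodic rays are smooth. So every point of $\Omega$ is joined to some $f_{\Theta,r}$ by a path in $\{M\le r\}$ along which all angles of period at most $N$ are stable. By Lemma \ref{lem:stable}(3), the landing pattern of these angles is constant on the path.

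For each $N$ take such a path $E_N$ starting within distance $1/N$ of $f$. Let $E$ be the Hausdorff limit of a subsequence. It is a continuum containing $f$ and some $f_{\Theta,r}$. For $g\in E$, Lemma \ref{lem:stable}(3) applied at $f$ and at $g$ gives $g\asymp f$.
\end{proof}

\subsection{Continuity and the Biaccessibility Dimension}\label{sub:h}

\begin{proof}[{\bf Proof of Theorem \ref{theo:h}}]
Let $f_k\to f$, and let $r$ exceed $M(f)$ and all $M(f_k)$. By Theorem \ref{theo:escape} there are portraits with $f_k\asymp f_{\Theta_k,r}$. Every subsequence has a further subsequence along which $\Theta_k\to\Theta$. Since $\asymp$ is closed, $f\asymp f_{\Theta,r}$. Along that subsequence Theorem \ref{theo:portrait} gives $h(f_k)=h(\Theta_k)\to h(\Theta)=h(f)$. So $h$ is continuous.

Put $D(f)=\log d\cdot\dim_HB(f)$. This function is continuous and equals the classical core entropy on PCF maps \cite[Theorem 1.1 and (1.1)]{Gao26}. Both $D$ and $h$ are constant on each curve $r\mapsto f_{\Theta,r}$, by Proposition \ref{prop:shift}(3). For strictly preperiodic $\Theta$ they agree at its limit $f_\Theta$, by Theorem \ref{theo:portrait}. Such portraits are dense, so $D=h$ at every $f_{\Theta,r}$.

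Suppose that $O=\{M<r,\ D\ne h\}$ is nonempty. Take $\mm=(1,\dots,1)$ and choose $g_0\in O$ as in Lemma \ref{lem:X}. Let $\Sigma$ be the set of angles whose orbit contains one of the $\arg\Phi_i(g_0)$, $i\le j$. It is countable and contains no periodic angle. The landing pattern of the rays with angles outside $\Sigma$ determines $B$ up to a countable set and $\Bp$ up to a finite set. Hence it determines $D$ and $h$.

If $j<\nu$, these rays are smooth for all maps in $X\cap O$, and they move holomorphically over its regular part. By the $\lambda$-lemma \cite{MSS83} their landing pattern is locally constant there. The regular part of $X$ is connected and dense, and $D-h$ is continuous. So $D-h$ is a nonzero constant on $X$. Then $X\subset O$, contrary to Lemma \ref{lem:X}.

If $j=\nu$, the same rays are smooth along the path of Lemma \ref{lem:radial}. By hyperbolicity their landing points follow the motion of the Julia set. So $D-h$ is constant along a path that ends at some $f_{\Theta,r}$, again a contradiction. Thus $D=h$.

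Finally let $d=2$. The functions $h$ and $h_{\rm core}$ are continuous on $\M$, and they agree at PCF parameters, whose closure contains $\partial\M$. Both are constant on each component of the interior of $\M$, by Lemma \ref{lem:stable} and by \cite{LTYY} respectively. So they agree on $\M$.
\end{proof}

\section{Pruning Theory of Critical Portraits}\label{sec:pruning}

Call a portrait {\bf admissible} if $f_{\Theta,r}\in\Pc(\mm)$. By Proposition \ref{prop:shift}(2), this property is kept whenever the chords are moved so that chords with a common end continue to have one. The goal of this section is the following.

\begin{keythm}\label{theo:descent}
Let $\Theta$ be admissible and strictly preperiodic. Let $t>h(\Theta)$ and $r>0$. Then $f_{\Theta,r}$ is joined to $z^d$ by a path in $\Pc(\mm)\cap\{h<t,\ M\le r\}$.
\end{keythm}

Subsection \ref{sub:prune} constructs a piecewise linear path of portraits. Subsection \ref{sub:windows} describes how the periodic leaves change along one segment of it. Subsection \ref{sub:bridge} bypasses the intervals of large entropy, and Subsection \ref{sub:end} completes the proofs. We identify a subset of $\bbT$ with its preimage in $\bbR$, and an interval of length at most one with its image in $\bbT$.

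\subsection{Pruning the Hubbard Tree}\label{sub:prune}
Fix $\Theta$ as in Theorem \ref{theo:descent} and put $g=f_\Theta$. The Julia set of $g$ is a dendrite. Let $T$ be the smallest subtree that contains the critical orbits. Let its vertex set $V$ consist of those orbits and the branch points of $T$, so that $g(V)\subset V$. For $v\in V$ let $A_v$ be the finite set of angles of the rays landing at $v$, and put $A=\bigcup_vA_v$. The sets $A_v$ are pairwise unlinked, and $\sigma(A_v)\subset A_{g(v)}$. Each chord of $\Theta$ has both ends in $A_v$ for some critical point $v$.

We delete the angles of $A$ one by one. Let $e$ be an end of the current tree, with neighbor $e'$. The rays landing at $e'$ separate the branches of $T$ at $e'$. So the angles $\beta_1<\dots<\beta_q$ of $A_e$ lie between two consecutive angles of $A_{e'}$, and no other remaining angle lies between those two. Delete $\beta_q,\dots,\beta_2$ in this order, and call these {\bf inner steps}. Then delete $\beta_1$, together with $e$ and its edge, and call this an {\bf end step}. When only one vertex is left, perform its inner steps and stop. We obtain sets
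\[
A=A^0\supset A^1\supset\dots\supset A^N,\qquad \#A^N=1\ \text{in}\ \bbT.
\]
For $x\in\bbR$ put $\rho_k(x)=\max\{y\in A^k:y\le x\}$. For each $k$ and each vertex $v$,
\begin{equation}\label{eq:rho}
\rho_k(A_v)\ \text{is a single angle of $\bbT$ or is contained in}\ A_v.
\end{equation}
This is clear from the order of deletion if $v$ is in the current tree. If it is not, the rays at $v$ do not separate the current tree. Then $A_v$ lies in one component of $\bbT\setminus A^k$, and $\rho_k$ is constant on it.

Define maps of $\bbR$ by
\[
\tau_k(x)=\rho_k(dx),\qquad \psi_k(x)=\lim_{n\to\infty}d^{-n}\tau_k^n(x).
\]
The limit exists because $|\tau_k(x)-dx|\le1$. The map $\psi_k$ is nondecreasing, and
\[
\psi_k(x+1/d)=\psi_k(x)+1/d,\qquad d\,\psi_k=\psi_k\circ\tau_k .
\]

Let $\psi$ be any nondecreasing map that commutes with translation by $1/d$. Applying $\psi$ to the ends of the chords of $\Theta$ gives an admissible portrait $\psi(\Theta)$. This is clear for the strictly increasing maps $(1-s)\,{\rm id}+s\psi$ with $0\le s<1$, and it follows for $s=1$ by compactness. Put $\Theta_k=\psi_k(\Theta)$. Then $\Theta_0=\Theta$, since $\psi_0$ is the identity on $A$. All chords of $\Theta_N$ have the same critical value, and it is fixed by $\sigma$.

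Until Subsection \ref{sub:end} we fix one step, $A^{k+1}=A^k\setminus(\beta+\bbZ)$. Let $\alpha$ be the predecessor of $\beta$ in $A^k$. Let $\gamma=\beta$ in an inner step, and let $\gamma$ be the successor of $\beta$ in $A^k$ in an end step. In both cases $\alpha$ and $\gamma$ belong to the same set $A_v$. Put
\[
\theta_-=\psi_{k+1}(\alpha),\qquad\theta_+=\psi_k(\beta).
\]
Since $\psi_{k+1}\le\psi_k$, we have $\theta_-\le\theta_+$. For $\theta=(1-s)\theta_-+s\theta_+$ with $0\le s\le1$, put $\psi^\theta=(1-s)\psi_{k+1}+s\psi_k$. Then
\begin{equation}\label{eq:psi}
d\,\psi^\theta(x)=
\begin{cases}
\theta+j&\text{if}\ \tau_k(x)=\beta+j,\ j\in\bbZ,\\
\psi^\theta(\tau_k(x))&\text{otherwise.}
\end{cases}
\end{equation}
Indeed, this holds for $s=0$ and $s=1$, and it is linear in $s$. If $\theta_-=\theta_+$, then \eqref{eq:psi} gives $\psi_k=\psi_{k+1}$ and there is nothing to study. So assume $\theta_-<\theta_+$, and put
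\[
\Theta(\theta)=\psi^\theta(\Theta),\qquad H(\theta)=h(\Theta(\theta)).
\]
This is a path of admissible portraits from $\Theta_{k+1}$ to $\Theta_k$. The function $H$ is continuous by Theorem \ref{theo:portrait}.

Let $x\in A$. If $\tau_k^j(x)\in\beta+\bbZ$ for some least $j\ge1$, then $d^j\psi^\theta(x)-\theta$ is a constant integer. We then call $x$ and $\psi^\theta(x)$ {\bf moving}. Otherwise $\psi^\theta(x)$ is a rational constant, and we call both {\bf resting}. The two ends of a chord are of the same kind.

Let $P(\theta)=\psi^\theta(A^k)$ in an inner step and $P(\theta)=\psi^\theta(A^{k+1})$ in an end step. Put $I(\theta)=(\psi^\theta(\alpha),\psi^\theta(\gamma))$.

\begin{lemm}\label{lem:P}
Let $\theta_-<\theta<\theta_+$.
\begin{enumerate}[(1)]
\item $I(\theta)$ is the component of $\bbR\setminus P(\theta)$ that contains $\theta$.
\item The set $\sigma(P(\theta))$ and the critical values of $\Theta(\theta)$ lie in $P(\theta)\cup\{\theta\}$. The images of a resting point are resting points of $P(\theta)$.
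\item The moving chords of $\Theta(\theta)$ are disjoint from the resting ones.
\end{enumerate}
\end{lemm}

\begin{proof}
Each $\psi^\theta(x)$ is an affine function of $\theta$ with slope at most $1/d$. The point $\psi^\theta(\alpha)$ equals $\theta$ at $\theta_-$, and $\psi^\theta(\beta)$ equals $\theta$ at $\theta_+$. So $\psi^\theta(\alpha)<\theta<\psi^\theta(\beta)\le\psi^\theta(\gamma)$, and (1) follows because $\psi^\theta$ is monotone. Item (2) follows from \eqref{eq:psi}. A common end of a moving and a resting chord would have $\theta$ in its forward orbit, and that orbit lies in $P(\theta)$. This contradicts (1).
\end{proof}

\subsection{Windows and the Monotonicity of Pruning}\label{sub:windows}
Here $\theta$ ranges over $(\theta_-,\theta_+)$ unless we say otherwise. We start with two elementary lemmas.

\begin{lemm}\label{lem:persist}
Let $S\subset\bbT$ be finite, with $\sigma(S)\subset S$ and $S\cap P(\theta)=\emptyset$.
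\begin{enumerate}[(1)]
\item Let $U\subset(\theta_-,\theta_+)$ be an interval that contains $\theta$ and misses $S$. For all $\theta'\in U$ we have $S\cap P(\theta')=\emptyset$, and every leaf of $\Theta(\theta)$ with ends in $\sigma^{-1}(S)$ is a leaf of $\Theta(\theta')$.
\item If $S$ misses $I(\theta)$, then $S$ misses $(\theta_-,\theta_+)$.
\end{enumerate}
\end{lemm}

\begin{proof}
A resting point of $P(\theta')$ lies in $P(\theta)$, and a moving point has $\theta'$ in its orbit. So neither lies in $S$. Hence $S$ contains no critical value of $\Theta(\theta')$, and no end of a chord crosses $\sigma^{-1}(S)$ as $\theta'$ runs over $U$. This proves (1).

For (2), let $U$ be the component of $(\theta_-,\theta_+)\setminus S$ containing $\theta$. By (1) the ends of $I(\theta')$ never meet $S$ for $\theta'\in U$, so $I(\theta')$ misses $S$. An end $z\in S$ of $U$ inside $(\theta_-,\theta_+)$ would lie in $I(z)$, and hence in $I(\theta')$ for $\theta'$ near $z$. So there is no such end.
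\end{proof}

\begin{lemm}\label{lem:pull}
Let $x,y$ lie in the same piece of $\Theta(\theta)$, and suppose that the arc $(\sigma x,\sigma y)$ misses $P(\theta)\cup\{\theta\}$. Then $\sigma$ maps $(x,y)$ bijectively onto this arc, and $(x,y)$ misses $P(\theta)$. In particular, if $(x,y)$ contains $\theta$, then it lies in $I(\theta)$.
\end{lemm}

\begin{proof}
The image arc contains no critical value, so $(x,y)$ lies in the piece. The rest follows from Lemma \ref{lem:P}.
\end{proof}

Suppose that a periodic leaf bounds an arc in $I(\theta)\setminus\{\theta\}$. Pull the arc back along the orbit of the leaf. By Lemma \ref{lem:pull} it shrinks by the factor $d$ at each step until it contains $\theta$. This must happen, since the orbit is finite. Hence
\begin{equation}\label{eq:capture}
\text{some pullback of the arc is shorter, contains $\theta$ and lies in $I(\theta)$.}
\end{equation}

\begin{defi}
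An interval $(a,b)$ is a {\bf window} at $\theta$ if $\theta\in(a,b)$ and $[a,b]\subset I(\theta)$, the chord $ab$ is a periodic leaf of $\Theta(\theta)$, and the orbits of $a$ and $b$ miss $(a,b)\cup P(\theta)$.
\end{defi}

By Lemma \ref{lem:persist}(1), a window at $\theta$ is a window at every $\theta'\in(a,b)\cap(\theta_-,\theta_+)$.

\begin{lemm}\label{lem:nested}
Two windows at the same $\theta$ are nested.
\end{lemm}

\begin{proof}
Otherwise they are $(a,b)$ and $(a',b')$ with $a<a'<\theta<b<b'$. The two leaves cross, so they have the same itinerary, and $aa'$ is a leaf. Apply \eqref{eq:capture} to $(a,a')$. We get a shorter interval that contains $\theta$ and whose left end is in the orbit of $a$. That end is not in $(a,b)$, so it is at most $a$. The interval therefore contains $(a,a')$, a contradiction.
\end{proof}

The next lemma is where the tree is used.

\begin{lemm}\label{lem:types}
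Put $c=\#A+\#V+1$. For each $\theta$, all but at most $c$ of the cycles $\Oc$ of $\Theta(\theta)$ miss $P(\theta)$ and satisfy one of the following:
\begin{enumerate}[(i)]
\item $\Oc$ misses $I(\theta)$;
\item $\Oc$ contains the ends of a window at $\theta$ that is disjoint from $\Oc$.
\end{enumerate}
\end{lemm}

\begin{proof}
Write $\psi=\psi^\theta$ and $I=I(\theta)$. Discard the at most $\#A+1$ cycles that meet $\psi(A)\cup\{\theta\}$, and let $\Oc$ be any other cycle that meets $I$.

Suppose first that some class in $\Oc$ has two angles in $I$. Let $(a,b)\subset I$ be a shortest interval whose ends belong to one class in $\Oc$. It misses $\Oc$, because the classes are unlinked and have at least two angles each. It contains $\theta$ by \eqref{eq:capture}. So (ii) holds.

Now suppose that no class in $\Oc$ has two angles in $I$. We show that there are at most $\#V$ such cycles. Say that a leaf {\bf splits} a vertex $v$ if it separates two points of $\psi(A_v)$. Some leaf with ends in $\Oc$ has exactly one end in $I$. It separates $\psi(\alpha)$ from $\psi(\gamma)$, so it splits a vertex.

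{\bf Claim}. If a leaf $\ell$ with ends in $\Oc$ splits $v$, then $\sigma(\ell)$ splits $g(v)$.

Choose consecutive angles $x,y$ of $A_v$ such that $\ell$ separates $\psi(x)$ from $\psi(y)$. The chord $xy$ crosses no chord of $\Theta$. Since $\psi$ is monotone, the chord $\psi(x)\psi(y)$ crosses no chord of $\Theta(\theta)$. As it crosses $\ell$, it lies in the closure of the region that contains $\ell$. Let $L$ be the piece of that region. On the part of $\bbT$ in this closure, $\sigma$ agrees with the monotone map $\kappa_L$, which is strictly increasing near the ends of $\ell$. Hence $\sigma(\ell)$ separates $\sigma\psi(x)$ from $\sigma\psi(y)$.

By \eqref{eq:psi}, $\tau_k(x)$ and $\tau_k(y)$ are then distinct in $\bbT$. They lie in $\rho_k(A_{g(v)})$, hence in $A_{g(v)}\cap A^k$ by \eqref{eq:rho}. If neither is $\beta$, then \eqref{eq:psi} shows that $\sigma(\ell)$ splits $g(v)$. If one is $\beta$, the step is inner, we have $\alpha,\beta\in A_{g(v)}$, and $\sigma(\ell)$ separates $\theta$ from a point of $\psi(A_{g(v)})$. Were $g(v)$ not split, $\sigma(\ell)$ would separate $\theta$ from both $\psi(\alpha)$ and $\psi(\beta)$. Both of its ends would then lie in $I$, which we have excluded. The claim is proved.

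So there is a leaf $\ell$ with ends in $\Oc$ and a periodic vertex $v$ such that $\sigma^n(\ell)$ splits $g^n(v)$ for all $n\ge0$. A periodic vertex $v'$ is not critical, so $A_{v'}$ lies on one side of each chord of $\Theta$. Hence $\psi(A_{v'})$ lies on one closed side of each chord of $\Theta(\theta)$. A leaf that splits $v'$ cannot lie on the opposite side, so all such leaves lie in the same piece. Thus $v$ determines the itinerary of $\ell$, and with it the cycle $\Oc$.
\end{proof}

\begin{prop}\label{prop:monotone}
We have $h(\Theta_{k+1})\le h(\Theta_k)$.
\end{prop}

\begin{proof}
Discard the finitely many cycles of $\Theta_{k+1}=\Theta(\theta_-)$ whose angles have the same period as some periodic angle in $\psi_k(A)\cup\psi_{k+1}(A)$. Take any finite family of the remaining cycles. For $\theta$ close to $\theta_-$ they are also cycles of $\Theta(\theta)$. They miss the interval $[\psi^\theta(\alpha),\theta]$, because it shrinks to the point $\theta_-\in\psi_{k+1}(A)$. So none of them satisfies (ii) of Lemma \ref{lem:types}, and all but $c$ of them satisfy (i).

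By Lemma \ref{lem:persist}, the leaves of a cycle satisfying (i) persist on all of $(\theta_-,\theta_+)$. They persist at $\theta_+$ too, since they avoid the ends of the chords of $\Theta_k$. The constant $c$ does not depend on the finite family. Hence $\Bp(\Theta_{k+1})\setminus\Bp(\Theta_k)$ is finite.
\end{proof}

\subsection{Bridges through Misiurewicz Polynomials}\label{sub:bridge}
Let $t_0>h(\Theta_k)$, and let $(a,b)$ be a component of $\{H>t_0\}$. By Proposition \ref{prop:monotone} we have $[a,b]\subset(\theta_-,\theta_+)$ and $H(a)=H(b)=t_0$. We shall get from a point near $a$ to a point near $b$ without crossing the middle of $(a,b)$.

\begin{lemm}\label{lem:exhaust}
Every compact subinterval of $(a,b)$ lies in a window whose closure is contained in $(a,b)$.
\end{lemm}

\begin{proof}
Let $\theta\in(a,b)$. Since $H(\theta)>H(a)$, infinitely many cycles of $\Theta(\theta)$ are not contained in $\Bp(\Theta(a))$. By Lemmas \ref{lem:types} and \ref{lem:persist}, all but finitely many of them give windows at $\theta$ that do not contain $a$. Distinct cycles give distinct left ends, so one of these left ends is greater than $a$. In the same way some window at $\theta$ has right end less than $b$. By Lemma \ref{lem:nested}, the smaller of the two has its closure in $(a,b)$.

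So windows with closure in $(a,b)$ cover $(a,b)$, and any two of them that meet are nested. In a finite cover of a compact subinterval the maximal members are disjoint. Hence one of them contains the subinterval.
\end{proof}

\begin{lemm}\label{lem:leaf}
For each small $\varepsilon>0$ there are $u\in(a,a+2\varepsilon)$ and $u'\in(b-2\varepsilon,b)$ with the following properties. The chord $uu'$ is a strictly preperiodic leaf of $\Theta(u)$. We have $[u,u']\subset I(u)$. No angle $\sigma^j(u)$ or $\sigma^j(u')$ with $j\ge1$ lies in $[u,u']$.
\end{lemm}

\begin{proof}
By Lemma \ref{lem:exhaust} there are windows $(a_1,b_1)$ and $(a_2,b_2)$ with
\[
a<a_2<a_1<a+\varepsilon,\qquad b-\varepsilon<b_1<b_2<b.
\]
Fix an irrational $\theta\in(a+3\varepsilon,b-3\varepsilon)$, and work with $\Theta(\theta)$.

Let $K_n$ be the pullback of $K_0=[a_2,a_1]$ by $\sigma^n$ along the periodic orbit of $a_1$. Let $K_n'$ be the pullback of $K_0'=[b_1,b_2]$ along the orbit of $b_1$. These arcs are shorter than $\varepsilon$, and each has an end in one of the two orbits. The orbits miss $(a_1,b_1)$, so none of the arcs contains $\theta$. By Lemma \ref{lem:P}(2) and induction, none of them meets $P(\theta)$. So they contain no critical value, and for $n\ge1$ the set $K_n\cup K_n'$ lies in a single piece. Let $x_n\in K_n$ and $y_n\in K_n'$ be the ends that $\sigma^n$ sends to $a_2$ and $b_2$. Then $x_ny_n$ is a leaf.

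Let $p$ be the period of $a_1$ and $b_1$, and put $\ell=x_py_p$. We have $a_2<x_p<a_1$ and $b_1<y_p<b_2$. The orbits of $a_2$ and $b_2$ miss $(a_2,b_2)$. So every leaf $\sigma^j(\ell)$, $j\ge0$, with ends in $[x_p,y_p]$ is strictly preperiodic and has $j<p$. Among these choose one that bounds a shortest interval $[u,u']\subset[x_p,y_p]$. By \eqref{eq:disjoint} and minimality, no forward image of $uu'$ has an end in $[u,u']$.

We claim that $\theta\in(u,u')$. If not, pull $(u,u')$ back along $\sigma^{j-1}(\ell),\dots,\ell$ using Lemma \ref{lem:pull}. The arcs shrink and miss $P(\theta)$ until one of them contains $\theta$. This happens at $\ell$ at the latest, since $(x_p,y_p)$ is the only arc bounded by $\ell$ that misses $P(\theta)$. That arc is shorter than $(u,u')$, and by \eqref{eq:disjoint} its leaf does not cross $\ell$. So it lies in $[x_p,y_p]$, contrary to minimality. The claim follows.

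The points $u,u'$ lie in arcs $K_n,K_n'$, so they are within $\varepsilon$ of the complement of $(a_1,b_1)$. As $u<\theta<u'$, this gives $u<a+2\varepsilon$ and $u'>b-2\varepsilon$. Apply Lemma \ref{lem:persist}(1) with $U=[u,u']$ and with $S$ the forward orbit of $\{\sigma(u),\sigma(u')\}$. It shows that $uu'$ is a leaf of $\Theta(u)$. Finally $(a_2,b_2)$ is a window at $u$, so $[u,u']\subset I(u)$.
\end{proof}

\begin{prop}\label{prop:bridge}
Let $u,u'$ be as in Lemma \ref{lem:leaf}, and let $t$ exceed $H(u)$ and $H(u')$. For each $r>0$, the polynomials $f_{\Theta(u),r}$ and $f_{\Theta(u'),r}$ are joined by a path in $\Pc(\mm)\cap\{h<t,\ M\le r\}$.
\end{prop}

\begin{proof}
Rotate all resting chords of $\Theta(u)$ and of $\Theta(u')$ by $d^{-n}$, where $n$ is large, and call the results $\Xi$ and $\Xi'$. By Lemma \ref{lem:P}(3) these are admissible portraits, and $h<t$ during the rotation. The rotated chords are strictly preperiodic. So are the moving chords, because their ends are eventually mapped to $u$ or $u'$. The chord $uu'$ is still a leaf of $\Xi$. We shall prove that $f_\Xi=f_{\Xi'}$.

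Let $\mathcal Y$ consist of the arc $[u,u']$ and the arcs $[\psi^u(x),\psi^{u'}(x)]$ for moving $x\in A$. By \eqref{eq:psi}, $\sigma$ maps each of the latter bijectively onto a member of $\mathcal Y$, and some iterate maps it onto $[u,u']$.

No critical value of $\Xi$ is interior to a member of $\mathcal Y$. Indeed, the orbit of a critical value of $\Theta(u)$ lies in the union of $P(u)$ and the orbit of $u$, and this union misses $(u,u')$. The orbit of the critical value of a resting chord lies in $P(u)$ and so misses the closed arc $[u,u']$. Such a value is at positive distance from the members of $\mathcal Y$, and it stays outside them after the small rotation.

We show that for $f_\Xi$ the rays at the two ends of each member of $\mathcal Y$ land together. For $[u,u']$ this follows from Proposition \ref{prop:landing}. Suppose that it holds for $\sigma(Y)$, where $Y\in\mathcal Y$. The two rays at the ends of $\sigma(Y)$ bound an open sector that contains the rays with angles interior to $\sigma(Y)$. Each critical value of $f_\Xi$ is the landing point of a ray whose angle is a critical value of $\Xi$. So the sector contains no critical value of $f_\Xi$. It therefore lifts conformally to a sector bounded by the rays at the ends of $Y$, and these rays land together.

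Now take a chord of $\Xi'$. If it is resting, it is a chord of $\Xi$. If it is moving, each of its ends is joined by a member of $\mathcal Y$ to an end of the corresponding chord of $\Xi$. In both cases its two rays land at a common critical point of $f_\Xi$. The uniqueness in Proposition \ref{prop:landing} gives $f_{\Xi'}=f_\Xi$.

The required path performs the rotation, follows $f_{\Xi,s}$ as $s$ decreases from $r$ to $0$, passes through $f_\Xi$, returns along $f_{\Xi',s}$, and undoes the rotation. Between the two rotations $h$ is constant, by Proposition \ref{prop:shift}(3) and the continuity of $h$.
\end{proof}

\subsection{The Connectedness of Sublevel Sets}\label{sub:end}

\begin{proof}[{\bf Proof of Theorem \ref{theo:descent}}]
Choose $t_0$ with $h(\Theta)<t_0<t$. By Proposition \ref{prop:monotone}, $h(\Theta_k)<t_0$ for all $k$. Consider the path $\Theta(\theta)$ between $\Theta_{k+1}$ and $\Theta_k$. By uniform continuity, $H$ reaches the value $t$ on only finitely many components $(a,b)$ of $\{H>t_0\}$. For each of them choose $\varepsilon$ so small that $H<t$ on $[a,a+2\varepsilon]\cup[b-2\varepsilon,b]$, and take $u,u'$ from Lemma \ref{lem:leaf}. In the path $\theta\mapsto f_{\Theta(\theta),r}$, replace the part over $[u,u']$ by the path of Proposition \ref{prop:bridge}. Doing this for every $k$, we join $f_{\Theta,r}$ to $f_{\Theta_N,r}$ inside $\Pc(\mm)\cap\{h<t,\ M\le r\}$.

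The portrait $\Theta_N$ consists of one polygon, whose critical value $y$ is fixed by $\sigma$. Put $\zeta=e^{2\pi iy}$, so that $\zeta^{d-1}=1$. The map $z^d+\zeta s$ is conjugate to $z^d+s$ by a rotation. Let $s_0>0$ be the value at which $z^d+s$ has a parabolic fixed point. For $s>s_0$ the critical value of $z^d+\zeta s$ lies on the ray of angle $y$, so these maps form the curve $r'\mapsto f_{\Theta_N,r'}$. For $0\le s<s_0$ the Julia set is a Jordan curve and $h=0$. By continuity $h=0$ for all $s\ge0$. Decreasing $s$ to $0$ completes the path.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{theo:main}}]
Let $F=\{f\in\Pc(\mm):h(f)\le t,\ M(f)\le r\}$. This set is compact and contains $z^d$. Let $f\in F$ and $\delta>0$. By Theorem \ref{theo:escape}, a continuum in $\Pc(\mm)\cap\{M\le r+\delta\}$ on which $h=h(f)$ joins $f$ to some $f_{\Theta,r+\delta}$. Rotate each polygon of $\Theta$ slightly, so that the portrait becomes strictly preperiodic while $h<t+\delta$ throughout. Then apply Theorem \ref{theo:descent}. We obtain a continuum in
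\[
\Pc(\mm)\cap\{h\le t+\delta,\ M\le r+\delta\}
\]
that contains $f$ and $z^d$. A Hausdorff limit of these continua as $\delta\to0$ is a continuum in $F$ that contains $f$ and $z^d$. Hence $F$ is connected. The first statement is the case $\mm=(1,\dots,1)$ and $r=0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{theo:vein}}]
Fix $\delta>0$. Consider finite chains in $\Cc_d\cap\Pc(\mm)$ that start at $f$, have steps shorter than $\delta$, and along which $h$ does not increase. Let $t$ be the infimum of $h$ over the points that such chains reach. A limit point $f^*$ of a minimizing sequence can be reached in one more step, and $h(f^*)=t$. By Theorem \ref{theo:main} there is a chain with steps shorter than $\delta$ from $f^*$ to $z^d$ inside $\Cc_d\cap\Pc(\mm)\cap\{h\le t\}$. By the minimality of $t$, each of its points in turn is reached and has entropy $t$. So $z^d$ is reached.

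Let $W$ be a Hausdorff limit of such chains from $f$ to $z^d$, taken as $\delta\to0$. It is a continuum, and $h(W)=[0,h(f)]$. Let $g_1,g_2\in W$ have the same entropy $s$. Approximate them by points of the chains. On the subchain between these points, $h$ lies between its two end values. A Hausdorff limit of the subchains is therefore a continuum in $W\cap h^{-1}(s)$ that contains $g_1$ and $g_2$.
\end{proof}

\end{document}
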